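\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newcommand{\bbA}{\mathbb A}\newcommand{\bbE}{\mathbb E}
\newcommand{\bbL}{\mathbb L}\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbI}{\mathbb I}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\fD}{\mathfrak D}\newcommand{\e}{\varepsilon}
\newcommand{\tmix}{t_{\rm mix}}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\gap}{gap}

\title[Cutoff for zero range processes among conductances]{Universality of cutoff for zero range processes among arbitrary conductances}
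\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the zero range process at positive density on a connected graph with $n$ sites and arbitrary conductances. The jump rates may depend on the site, and their increments lie in a fixed compact subset of $(0,\infty)$. The spectral gap $\lambda$ and the uniform mixing time $\tau$ of a single random walk always satisfy $\lambda\tau=O(\log n)$. We prove that, as soon as $\lambda\tau=o(\log n)$, the particle system has total variation cutoff at time $(2\gamma)^{-1}\log n$ and its spectral gap is asymptotic to $\gamma$. Here $\gamma$ is the gap of an explicit one--particle operator, the linearization of the hydrodynamic equation. No symmetry, degree bound, ellipticity of the conductances or scaling limit is required. Without any condition on the graph, we show that the mixing time has order $\lambda^{-1}\log n$. On the supercritical percolation cluster in a box we obtain almost sure cutoff at an explicit deterministic multiple of $N^2\log N$.

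\medskip
\noindent\emph{Key words}: zero range process, cutoff, spectral gap, random conductances, percolation, second class particle, Harnack inequality.

\smallskip
\noindent\emph{AMS subject classification}: 60K35, 60J27, 60K37, 82C44.
\end{abstract}

\maketitle

\section{Introduction}

The zero range process on a percolation cluster is a basic model of nonlinear diffusion in an irregular medium. Faggionato \cite{F} proved that, for almost every realization of i.i.d.\ conductances, the number of particles per site of the infinite cluster evolves on the diffusive scale according to
\begin{equation}\label{hydro}
\partial_t\rho=\sigma\Delta\phi(\rho).
\end{equation}
The medium enters only through the diffusivity $\sigma$ of one random walk, and the interaction only through $\phi$. Equilibrium fluctuations on the cluster were studied in \cite{GJ}.

We ask whether this description remains valid until equilibrium is reached. In the box $[-N,N]^d$, the slowest mode of \eqref{hydro} around a constant density $\rho$ decays at the microscopic rate $\gamma=\pi^2\sigma\phi'(\rho)/(4N^2)$. It falls below the size $N^{-d/2}$ of thermal fluctuations at time $(2\gamma)^{-1}\log N^d$. One therefore expects a \emph{cutoff}: the total variation distance to equilibrium should drop from one to zero around this time. A hydrodynamic limit cannot decide the question. It covers only times of order $N^2$, it has precision $o(1)$, and it concerns only the empirical density. We prove the prediction, and we show that it has little to do with percolation. The same formula holds on any weighted graph for which the trivial spectral bound on the uniform mixing time of one particle is not of the correct order.

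The order of the spectral gap of zero range processes with nearly linear rates was found in \cite{LSV} for cubes, and in \cite{BCDP} for the complete graph with site--dependent rates. Hermon and Salez \cite{HS1} transferred such estimates to all graphs. For site--independent rates they also derived an upper bound from linear test functions, and our theorem shows that these test functions are asymptotically optimal. For logarithmic Sobolev inequalities see \cite{DP,HS3}. Cutoff was proved on the complete graph in \cite{MS,HS2,T}. For constant rates on the cycle it follows from Lacoin's theorem on the exclusion process \cite{La}. Cutoff for exclusion on tori of any dimension was recently obtained by Chen \cite{C} and by Hermon, Kozma and Salez \cite{HKS}, who also treat graphs of moderate growth. See \cite{QS} for the binomial splitting process. In these last models the mean density solves a closed linear equation. This is false for the zero range process, and the resulting errors must be controlled relative to a signal which becomes polynomially small.

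Our starting point is the classical second class particle. Given the other particles, it is a time change of the random walk, so it is governed by an equation $\partial_tR=a(t,x)\bbL R$ with a rough random coefficient. This equation decreases the Dirichlet energy whatever the coefficient is. The use of a linearized parabolic equation in hydrodynamics goes back to Fritz \cite{Fr}, and the passage from one to many particles uses an identity of \cite{HS1}.

Two further ingredients are needed. The first is a Harnack inequality. The Krylov--Safonov theory \cite{KS} is not available on a general graph. We prove a substitute, with a small polynomial loss, which holds on every graph. It converts decay of the energy into decay in total variation. The second is a Homogenization Lemma, which replaces $a(t,x)$ by its thermodynamic value on all slow modes at once, with overwhelming probability and from every initial configuration. It plays the role of the Replacement Lemma in \cite{F}, but its proof uses neither blocks nor paths.

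Section \ref{models} contains the results and Section \ref{linear} studies the linear equation. The Homogenization Lemma is stated in Section \ref{homsec}, used there and in Section \ref{cutsec}, and proved in Section \ref{homproof}. Section \ref{allsec} treats arbitrary graphs, and the Appendix treats the percolation cluster.

\section{Models and results}\label{models}

\subsection{The environment}
Let $V$ be a set of $n\ge2$ sites, and let $\omega(x,y)=\omega(y,x)\ge0$ be conductances making $V$ connected. For functions on $V$ we write $\langle f\rangle=n^{-1}\sum_xf(x)$ and $\osc f=\max f-\min f$. The scalar product $(f,h)$, the variance $\Var f$ and the norms $\|f\|_p$ refer to the uniform probability measure, and $\|f\|=\|f\|_2$. We set
\[
\bbL f(x)=\sum_y\omega(x,y)\bigl(f(y)-f(x)\bigr),\qquad \cE(f,h)=(f,-\bbL h),\qquad \cE(f)=\cE(f,f).
\]
Let $S_t$ be the random walk with generator $\bbL$, let $p_t(x,y)$ be its transition probability and $\lambda$ its spectral gap. Its uniform mixing time is
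\[
\tau=\inf\bigl\{t:\ \max_{x,y}|np_t(x,y)-1|\le1/2\bigr\}.
\]
By the spectral decomposition, the maximum is attained on the diagonal, decreases with $t$, and lies between $e^{-\lambda t}$ and $ne^{-\lambda t}$. Hence
\begin{equation}\label{trivial}
\log2\le\lambda\tau\le\log(2n).
\end{equation}

\subsection{The zero range process}
Fix constants $0<a_-\le a_+$ and $0<\rho_-\le\rho_+$. Each site carries a rate function $g_x$ on $\bbN=\{0,1,\dots\}$ with $g_x(0)=0$, and there are $m$ particles. We assume that
\begin{equation}\label{rates}
a_-\le g_x(k+1)-g_x(k)\le a_+\quad(x\in V,\ k\in\bbN),\qquad \rho_-\le m/n\le\rho_+.
\end{equation}
The zero range process on $\bbN^V$ has generator
\[
\cL f(\eta)=\sum_{x,y}g_x(\eta(x))\,\omega(x,y)\bigl(f(\eta-\delta_x+\delta_y)-f(\eta)\bigr)
\]
and semigroup $P_t$. We write $|\eta|=\sum_x|\eta(x)|$ and $\Omega_k=\{\eta\in\bbN^V:|\eta|=k\}$.

Let $\nu$ be the product probability measure with
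\[
\nu(\eta(x)=k)\propto\frac{\varphi^k}{g_x(1)\cdots g_x(k)},
\]
where $\varphi$ is chosen so that $\nu(|\eta|)=m$. The measures $\nu$ and $\mu=\nu(\,\cdot\,|\,\Omega_m)$ are reversible. We denote by $\gap$ the spectral gap of $\cL$ on $\Omega_m$, and we put
\[
d(t)=\max_{\eta\in\Omega_m}\|P_t(\eta,\cdot)-\mu\|_{\rm TV},\qquad \tmix(\e)=\inf\{t:d(t)\le\e\}.
\]

Writing $g_x$ also for $g_x(\eta(x))$, we have $\nu(g_xf)=\varphi\,\nu(f(\cdot+\delta_x))$. Thus $\nu(g_x)=\Cov_\nu(g_x,\eta(x))=\varphi$. By \eqref{rates} it follows that $\varphi\in[a_-\rho_-,a_+\rho_+]$, that each moment of $\eta(x)$ is uniformly bounded, and that
\[
\bar a(x):=\frac{\varphi}{\Var_\nu\eta(x)}\in[a_-,a_+].
\]
The \emph{effective one--particle operator} is $\bbA f=\bar a\,\bbL f$. It is self--adjoint for the scalar product $\langle fh/\bar a\rangle$, with Dirichlet form $\cE$. We call $\gamma$ its spectral gap, so that $a_-\lambda\le\gamma\le a_+\lambda$. If $g_x=g$ for all $x$, and $\phi(\rho)$ denotes the value of $\varphi$ at density $\rho$, then $\bar a\equiv\phi'(m/n)$ and $\gamma=\phi'(m/n)\lambda$.

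\subsection{The cutoff}
We consider sequences of models with $n\to\infty$. The graph, the conductances, the rates and $m$ may all vary, while $a_\pm$ and $\rho_\pm$ are fixed. The symbol $\sim$ means that the ratio tends to one.

\begin{Th}\label{main}
Assume \eqref{rates} and
\begin{equation}\label{H}
\lambda\tau=o(\log n).
\end{equation}
Then, for every $\e\in(0,1)$,
\[
\gap\sim\gamma,\qquad \tmix(\e)\sim\frac{\log n}{2\gamma}.
\]
\end{Th}

\begin{Th}\label{all}
Assume only \eqref{rates}. Then, for every $\e\in(0,1)$,
\[
0<\liminf_{n\to\infty}\frac{\lambda\,\tmix(\e)}{\log n}\le\limsup_{n\to\infty}\frac{\lambda\,\tmix(\e)}{\log n}\le\frac3{a_-}.
\]
\end{Th}

In particular, on every graph the mixing time has the same order as for independent particles.

To state the application to percolation, let $\bbQ$ be the law of i.i.d.\ conductances on the bonds of $\bbZ^d$, $d\ge2$, with values in $\{0\}\cup[c_1,c_0]$, where $0<c_1\le c_0$. Suppose that $\bbQ(\omega(b)>0)$ is supercritical. Let $\cC$ be the infinite cluster and $\theta_*=\bbQ(0\in\cC)$. The diffusivity $\sigma>0$ in \eqref{hydro} is characterized, see \cite{F}, by
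\begin{equation}\label{sigma}
\theta_*\sigma|v|^2=\inf_\chi\sum_{k=1}^d\bbQ\Bigl[\omega(0,e_k)\bigl(v_k+\chi(T_{e_k}\omega)-\chi(\omega)\bigr)^2\,\bbI_{0\in\cC}\Bigr],\qquad v\in\bbR^d.
\end{equation}
Here $T_x$ is the shift and $\chi$ ranges over bounded Borel functions. On $\{0\in\cC\}$, let $\cC_N$ be the connected component of the origin in $\cC\cap[-N,N]^d$.

\begin{Th}\label{perc}
For $\bbQ$--almost every $\omega$ with $0\in\cC$, the graphs $\cC_N$ satisfy \eqref{H}. Hence every sequence of zero range processes on $\cC_N$ satisfying \eqref{rates} has cutoff. If $g_x=g$ is fixed and $m/|\cC_N|\to\rho>0$, then
\[
\gap\sim\frac{\pi^2\sigma\phi'(\rho)}{4N^2},\qquad \tmix(\e)\sim\frac{2d}{\pi^2\sigma\phi'(\rho)}\,N^2\log N.
\]
\end{Th}

We comment on the assumptions. Condition \eqref{H} holds whenever $\lambda\tau$ is bounded, for instance on Cayley graphs of bounded degree and moderate growth \cite{DS}. It also allows high dimensions. Taking the $k$--th Cartesian power of a graph preserves $\lambda$ and adds at most $\log(2k)$ to $\lambda\tau$. Hence \eqref{H} holds for powers of arbitrary graphs when $k\to\infty$, in particular for the hypercube. Some condition is needed for the formula: $n$ independent particles on the complete graph mix at time $\lambda^{-1}\log n$, twice the value in Theorem \ref{main}. We do not decide whether cutoff, at some other time, always occurs when \eqref{H} fails, as it does on expanders.

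The condition on the rates is that of \cite{HS3}. It is stronger than the monotonicity assumed in \cite{F}, and monotonicity alone would not suffice. For bounded rates, emptying a site of $\cC_N$ that holds all the particles takes a time of order at least $N^d$, which exceeds $N^2\log N$ when $d\ge3$.

\smallskip
Below, $C,c>0$ denote constants depending only on $a_\pm,\rho_\pm$, which may change from line to line. By rescaling time \emph{we assume $\lambda=1$ in Sections \ref{linear}--\ref{allsec}}. Condition \eqref{H} is in force in Sections \ref{homsec}--\ref{homproof}. There, factors $n^{o(1)}$ are uniform in the configurations, functions and times under consideration.

\section{The linear equation of the second class particle}\label{linear}

\subsection{Adding one particle}
For $f:\bbN^V\to\bbR$ and $\xi\in\bbN^V$, define $f^\xi:V\to\bbR$ by $f^\xi(x)=f(\xi+\delta_x)$. Let $\hat\mu=\nu(\,\cdot\,|\,\Omega_{m-1})$. The product form of $\nu$ gives
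\begin{equation}\label{add}
\mu(\xi+\delta_x)\,g_x(\xi(x)+1)=\frac zn\,\hat\mu(\xi),\qquad z:=\sum_x\mu(g_x)\in[a_-m,a_+m].
\end{equation}
As observed in \cite{HS1}, the Dirichlet forms of $\cL$ can therefore be written as
\begin{equation}\label{dir}
\fD_\mu(f,h)=z\,\hat\mu\bigl(\cE(f^\xi,h^\xi)\bigr),\qquad \fD_\nu(f,h)=n\varphi\,\nu\bigl(\cE(f^\xi,h^\xi)\bigr),
\end{equation}
where $\xi$ is the integration variable. Inserting $1=\sum_x\eta(x)/m$ in $\mu(f)$ and using \eqref{add}, we also get
\begin{equation}\label{mass}
c\,\mu(f)\le\hat\mu\bigl(\langle f^\xi\rangle\bigr)\le C\mu(f)\qquad\text{for }f\ge0.
\end{equation}
We will often use the basic coupling \cite[Chapter 2]{KL} of two copies $\xi_t,\xi'_t$ of the process. Each copy is Markov in the joint filtration, and $|\xi_t-\xi'_t|$ does not increase.

By a \emph{coefficient} we mean a function $a(t,x)\in[a_-,a_+]$ which is piecewise constant in $t$. By a \emph{solution} we mean a solution of
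\begin{equation}\label{eq}
\partial_tR_t=a(t,\cdot)\,\bbL R_t.
\end{equation}
Let $U_{s,t}$ be the map $R_s\mapsto R_t$, and $U_t=U_{0,t}$. Let $U_t^*$ be the same map for the reversed coefficient $a(t-\cdot,\cdot)$ on $[0,t]$. These are stochastic matrices, so $\max R_t$ decreases and $\min R_t$ increases. Since $\cE(f,a\bbL h)=-(\bbL f,a\bbL h)$ is symmetric in $f$ and $h$,
\begin{equation}\label{energy}
\cE(U_tf,h)=\cE(f,U^*_th),\qquad \frac d{dt}\cE(R_t)=-2(\bbL R_t,a\bbL R_t).
\end{equation}
Using $\|\bbL f\|^2\ge\cE(f)$ and $\|\bbL f\|\,\|f\|\ge\cE(f)$, we obtain
\begin{equation}\label{decay0}
\cE(R_t)\le e^{-2a_-t}\cE(R_0),\qquad \cE(R_t)\le\frac{\|R_0\|_\infty^2}{2a_-t}.
\end{equation}
Estimates valid for all coefficients apply to $U_t^*$ as well as to $U_t$.

To a trajectory $(\xi_t)$ of the zero range process we always associate the coefficient
\[
a(t,x)=g_x(\xi_t(x)+1)-g_x(\xi_t(x)).
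\]

\begin{Le}\label{inter}
For every $f$ and $\xi$,
\begin{equation}\label{back}
(P_tf)^\xi=\bbE_\xi\bigl[U_t^*f^{\xi_t}\bigr].
\end{equation}
For the stationary process with initial law $\hat\mu$,
\begin{equation}\label{forw}
(P_tf)^{\xi_t}=\bbE_{\hat\mu}\bigl[U_tf^{\xi_0}\,\big|\,\xi_t\bigr].
\end{equation}
\end{Le}

\begin{proof}
Given $(\xi_t)$, let $X_t$ jump from $x$ to $y$ at rate $a(t,x)\omega(x,y)$. Adding the rates shows that $\xi_t+\delta_{X_t}$ is a zero range process. The conditional transition matrix of $X$ over $[0,t]$ is $U^*_t$, which gives \eqref{back}. Reversing the stationary trajectory on $[0,t]$ gives \eqref{forw}.
\end{proof}

By \eqref{dir}, \eqref{forw} and Jensen's inequality,
\begin{equation}\label{dirdecay}
\fD_\mu(P_tf)\le z\,\bbE_{\hat\mu}\bigl[\cE(U_tf^{\xi_0})\bigr].
\end{equation}
Together with \eqref{decay0}, this recovers the bound $\gap\ge a_-$ of \cite{BCDP,HS1}. The measure $\mu$ does not depend on $\omega$. Applying this bound to $\omega\equiv1/n$, for which $\cE=\Var$, we find
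\begin{equation}\label{mf}
\Var_\mu f\le Cn\,\hat\mu\bigl(\Var f^\xi\bigr).
\end{equation}
Finally, let $\ell_\psi(\eta)=\sum_x\psi(x)\bigl(\eta(x)-\nu(\eta(x))\bigr)$. Then \eqref{back} shows that
\begin{equation}\label{lin}
(P_t\ell_\psi)^\xi-\bbE_\xi[U_t^*\psi]\quad\text{is constant on }V.
\end{equation}

\subsection{A Harnack inequality}
The rest of this section is deterministic. We set $\tau_1=\tau/a_-$.

\begin{Le}\label{twosided}
Every solution satisfies
\begin{equation}\label{sup}
\|R_{t+\tau_1}\|_\infty^2\le C\bigl(\|R_t\|^2+\tau\cE(R_t)\bigr).
\end{equation}
If $0\le R_t\le1$ and $R_t\not\equiv0$, then
\begin{equation}\label{inf}
\min R_{t+\tau_1}\ge c\,\|R_t\|^3\exp\bigl(-C\tau\cE(R_t)/\|R_t\|^2\bigr).
\end{equation}
\end{Le}

\begin{proof}
Put $f=R_t$ and $T=a_+\tau_1$. The chain with transition matrix $U_{t,t+\tau_1}$ is a time change of $S$ whose clock runs at a speed in $[a_-,a_+]$. Thus $R_{t+\tau_1}(x)=E_x[f(S_\zeta)]$ for a random time $\zeta\in[\tau,T]$. The law of $S_\tau$ has density between $1/2$ and $3/2$. Writing $E$ and $P$ for the stationary walk, we get
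\[
|R_{t+\tau_1}(x)|\le\tfrac32E\Bigl[\sup_{u\le T}|f(S_u)|\Bigr],\qquad
R_{t+\tau_1}(x)\ge\tfrac12E\Bigl[\inf_{u\le T}f(S_u)\Bigr]\quad\text{if }f\ge0.
\]
By the forward--backward decomposition \cite{LZ}, $2(f(S_u)-f(S_0))=M_u-(\hat M_T-\hat M_{T-u})$. Here $M$ and $\hat M$ are the Dynkin martingales of $f$ for the walk and for its time reversal, both of variance $2T\cE(f)$ at time $T$. Doob's inequality gives \eqref{sup}.

For \eqref{inf}, let $h=(f-\|f\|/2)_+$ and $B=\{h>0\}$. Then $\|h\|\ge\|f\|/2$, $\cE(h)\le\cE(f)$ and $0\le h\le\bbI_B$. If $P^B$ is the semigroup of the walk killed outside $B$, the spectral theorem and Jensen's inequality give
\[
P(S_u\in B\ \forall u\le T)\ge(h,P^B_Th)\ge\|h\|^2e^{-T\cE(h)/\|h\|^2}.
\]
On this event the infimum above is at least $\|f\|/2$.
\end{proof}

Apply \eqref{sup} to $R-\langle R_t\rangle$, recalling that $\Var\le\cE$ and $\tau\ge\log2$. This gives
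\begin{equation}\label{osc}
(\osc R_{t+\tau_1})^2\le C\tau\,\cE(R_t).
\end{equation}
Combining it with both bounds in \eqref{decay0}, we get
\begin{equation}\label{dob}
\osc R_{t+2\tau_1}\le Ce^{-a_-t}\osc R_0.
\end{equation}

\begin{Pro}[Harnack alternative]\label{harnack}
Let $R\ge0$ be a solution, $k\ge1$ an integer and $T=3k\tau_1$. Then
\[
\max R_T\le n^{-3}\max R_0\qquad\text{or}\qquad \max R_T\le Cn^{C/k}\min R_T.
\]
\end{Pro}

\begin{proof}
Suppose that the first inequality fails, and put $\delta=n^{-3/k}$. On one of the $k$ consecutive intervals of length $3\tau_1$, the maximum is multiplied by a factor at least $\delta$. After shifting time and normalizing, we have $\max R_0=1$ and $\max R_{3\tau_1}\ge\delta$. By the maximum principle it suffices to show that $\min R_{3\tau_1}\ge c\delta^C$. By \eqref{sup},
\begin{equation}\label{nontriv}
\|R_t\|^2+\tau\cE(R_t)\ge c\delta^2\qquad\text{for }t\in[\tau_1,2\tau_1].
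\end{equation}
Let $L\ge1$, and suppose that $\tau\cE(R_t)>L\|R_t\|^2$ throughout this interval. By \eqref{energy},
\[
\frac d{dt}\cE(R_t)\le-2a_-\frac{\cE(R_t)^2}{\|R_t\|^2}\le-\frac{2L}{\tau_1}\,\cE(R_t).
\]
Since $\tau\cE(R_{\tau_1})\le1/2$ by \eqref{decay0}, the left side of \eqref{nontriv} at $t=2\tau_1$ is at most $e^{-2L}$. This is impossible for $L=C+\log(1/\delta)$ with $C$ large. For this $L$ there is therefore $t\in[\tau_1,2\tau_1]$ with $\tau\cE(R_t)\le L\|R_t\|^2$. By \eqref{nontriv}, $\|R_t\|^2\ge c\delta^2/(1+L)$. Now \eqref{inf} gives $\min R_{3\tau_1}\ge\min R_{t+\tau_1}\ge c\delta^C$.
\end{proof}

\subsection{Changing the coefficient on few sites}

\begin{Le}\label{stab}
There is $\alpha\in(0,1)$, depending only on $a_\pm$, with the following property. Let $a,a'$ be coefficients which differ, at each time, on at most $\theta n$ sites. Let $U$ be associated with $a$, and let $R'$ be a solution for $a'$. If $0\le s\le t\le s+1$, then $e=U_{s,t}R'_s-R'_t$ satisfies
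\[
\cE(e)^{1/2}\le C\theta^\alpha\|\bbL R'_s\|_\infty,\qquad\text{and}\qquad \cE(e)^{1/2}\le C\theta^\alpha\osc R'_{s-1}\quad\text{if }s\ge1.
\]
\end{Le}

\begin{proof}
We use the perturbation argument of Meyers \cite{Me}. Lamberton's theorem \cite{Lam} states the following for the generator $\bbL$ of a symmetric Markov semigroup on a $\sigma$--finite measure space, and for $1<p<\infty$. If $\partial_tw=\bbL w+h$ on a bounded interval $I$ and $w$ vanishes at its left end, then $\|\bbL w\|_p\le K_p\|h\|_p$ for the space--time norms. The constant can be chosen independent of the finite graph and of $I$: rescale $I$ to $[0,1]$ and apply the theorem to countable disjoint unions of graphs. Taking the scalar product with $\bbL w$ gives $K_2\le1$. By Riesz--Thorin interpolation there is $p\in(2,4)$ with $K_p(1-a_-/a_+)<1$.

Now let $\partial_tw=a'\bbL w+h$, with zero initial value. Write the right side as $a_+\bbL w+[h-(a_+-a')\bbL w]$, apply the theorem to $a_+\bbL$, and absorb the last term. This gives $\|\bbL w\|_p\le C\|h\|_p$. We use this for $w_u=R'_u-R'_s$ on $[s,t]$, and for $w_u=(u-s+1)(R'_u-\min R'_{s-1})$ on $[s-1,t]$. It follows that $\|\bbL R'\|_{L^p([s,t]\times V)}$ is bounded by $C\|\bbL R'_s\|_\infty$ and by $C\osc R'_{s-1}$, respectively.

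The function $e_u=U_{s,u}R'_s-R'_u$ solves $\partial_ue=a\bbL e+(a-a')\bbL R'$ with $e_s=0$. By the inequalities of Young and H\"older,
\[
\frac d{du}\cE(e_u)\le C\|(a-a')\bbL R'_u\|^2\le C\theta^{1-2/p}\|\bbL R'_u\|_p^2.
\]
Integrating proves the lemma with $\alpha=1/2-1/p$.
\end{proof}

\section{The Homogenization Lemma}\label{homsec}

Fix $\Lambda\ge a_+$. Let $\cH$ be the span of the eigenfunctions of $-\bbA$ with eigenvalue in $(0,\Lambda]$, and let $\Pi$ be the corresponding spectral projection. We first note that
\begin{equation}\label{deloc}
\|\psi\|_\infty+\|\bbL\psi\|_\infty\le n^{o(1)}\cE(\psi)^{1/2}\quad(\psi\in\cH),\qquad \dim\cH\le n^{o(1)}.
\end{equation}
Indeed, $\psi=e^{\tau_1\bbA}\psi'$ with $\cE(\psi')\le e^{2\Lambda\tau_1}\cE(\psi)$, and $\langle\psi/\bar a\rangle=0$. So \eqref{osc} for the coefficient $\bar a$ gives $\|\psi\|_\infty^2\le B\cE(\psi)$, where $B=C\tau e^{2\Lambda\tau_1}=n^{o(1)}$. The same bound applies to $\bbA\psi\in\cH$. An $\cE$--orthonormal eigenbasis of $\cH$ then satisfies $\sum_i\psi_i(x)^2\le B$ and $\|\psi_i\|^2\ge c/\Lambda$, whence $\dim\cH\le C\Lambda B$.

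Given $s\in(0,1]$, define
\[
\Theta_\psi(\xi)=\cE\bigl(\bbE_\xi[U^*_s\psi]-e^{s\bbA}\psi\bigr)^{1/2}.
\]
Given also $\delta>0$, we call $\xi$ \emph{good} if $\Theta_\psi(\xi)\le\delta\,\cE(\psi)^{1/2}$ for all $\psi\in\cH$.

\begin{Le}[Homogenization Lemma]\label{hom}
Fix $\Lambda,s,\delta$ as above and $\e>0$. There is $b>0$ such that, for large $n$,
\[
\bbP_\xi(\xi_t\text{ is not good})\le e^{-n^b/2}\qquad\text{for all }\xi\in\Omega_{m-1},\ t\ge\e\log n.
\]
\end{Le}

The proof is postponed to Section \ref{homproof}. The lemma concerns only the mean of $U_s$, tested against slow modes. We now show that it determines the decay of the whole energy.

\begin{Pro}\label{decay}
Uniformly in $\xi\in\Omega_{m-1}$, $f:V\to\bbR$ and $0\le t\le\gamma^{-1}\log n$,
\[
\bbE_\xi\bigl[\cE(U_tf)\bigr]\le n^{o(1)}e^{-2\gamma t}\,\cE(f).
\]
\end{Pro}

\begin{proof}
Fix a small $\e>0$ and set $Q(f)=\cE(\Pi f)+\e\,\cE(f)$. We claim that $\Lambda,s,\delta$ can be chosen, independently of $n$, so that
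\begin{equation}\label{step}
\bbE_\xi[Q(U_sf)]\le e^{-(2\gamma-C\e)s}Q(f)\qquad\text{for all }f\text{ and all good }\xi.
\end{equation}
Assume $\Lambda s\le1$. Put $R_u=U_uf$, $f_1=\Pi f$ and $I=\cE(f)-\cE(R_s)$. By \eqref{energy}, $I\ge c\int_0^s\|\bbL R_u\|^2du$. Hence, for $u\le s$,
\begin{equation}\label{slowmove}
\cE\bigl(\Pi(R_u-f)\bigr)\le C\Lambda\|R_u-f\|^2\le C\Lambda sI.
\end{equation}
It follows that
\[
\cE(R_u-\Pi R_u)=\cE(R_u)-\cE(\Pi R_u)\ge\cE(f)-2\cE(f_1)-CI.
\]
Also $\|\bbL R_u\|^2\ge c\Lambda\,\cE(R_u-\Pi R_u)$. Integrating in $u$ and using $\Lambda s\le1$, we get $I\ge c\Lambda s\,(\cE(f)-2\cE(f_1))$. Since $I\ge0$, we can fix $\Lambda$ so large that
\begin{equation}\label{fast}
I\ge4\gamma s\bigl(\cE(f)-2\cE(f_1)\bigr).
\end{equation}
For good $\xi$, the first identity in \eqref{energy} gives
\[
\bbE_\xi[\cE(f_1,R_s)]=\cE\bigl(\bbE_\xi[U_s^*f_1],f\bigr)\le e^{-\gamma s}\cE(f_1)+\delta\cE(f).
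\]
Expanding $\cE(\Pi R_s)$ around $f_1$ and using \eqref{slowmove}, we obtain
\[
\bbE_\xi[Q(R_s)]\le Q(f)-2(1-e^{-\gamma s})\cE(f_1)+2\delta\cE(f)-(\e-C\Lambda s)\bbE_\xi[I].
\]
Choose $s\le\min(\e,1/\Lambda)$ with $C\Lambda s\le\e/2$, and $\delta=\e^2s$. By \eqref{fast} the right side is at most $(1-2\gamma s+C\e s)Q(f)$. This proves \eqref{step}.

For $t\ge\e\log n$, apply \eqref{step} and the Markov property at the times $\e\log n+js$, $j=0,1,\dots$, on the event that the configuration has been good at all these times so far. On the complementary event use Lemma \ref{hom} and the monotonicity of the energy. Since $\e\cE\le Q\le2\cE$,
\[
\bbE_\xi[\cE(U_tf)]\le\Bigl(\frac2\e\,e^{-(2\gamma-C\e)(t-\e\log n-s)}+\frac ts\,e^{-n^b/2}\Bigr)\cE(f)\le n^{C\e}e^{-2\gamma t}\cE(f)
\]
for large $n$. For $t<\e\log n$ the final bound follows from \eqref{decay0}. As $\e$ is arbitrary, the proof is complete.
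\end{proof}

We can now identify the spectral gap. Apply \eqref{dirdecay} and Proposition \ref{decay} to an eigenfunction of $\cL$, at $t=\gamma^{-1}\log n$. This gives $\gap\ge\gamma-o(1)$.

For the converse, choose $\psi$ with $\bbA\psi=-\gamma\psi$ and $\cE(\psi)=1$, and write $\ell=\ell_\psi$. By \eqref{dir}, $\fD_\mu(\ell)=z$. So there is a probability measure $\varsigma$ on the nonzero eigenvalues of $-\cL$ on $\Omega_m$ such that $\fD_\mu(\ell,P_t\ell)=z\int e^{-tu}\varsigma(du)$. With $s=1$, \eqref{dir} and \eqref{lin} give
\[
\int(e^{-u}-e^{-\gamma})^2\,\varsigma(du)=z^{-1}\fD_\mu(P_1\ell-e^{-\gamma}\ell)=\hat\mu(\Theta_\psi^2).
\]
This tends to zero by Lemma \ref{hom}, because $\hat\mu$ is invariant, $\Theta_\psi\le2$ and $\delta$ is arbitrary. Thus $\varsigma$ concentrates at $\gamma$, and $\gap\sim\gamma$. We also obtain
\begin{equation}\label{corr}
z^{-1}\fD_\mu(\ell,P_t\ell)\ge n^{-o(1)}e^{-\gamma t},\qquad 0\le t\le\gamma^{-1}\log n.
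\end{equation}

\section{Proof of the cutoff}\label{cutsec}

Fix $\e\in(0,1)$ and set $t_\pm=(1\pm\e)(2\gamma)^{-1}\log n$. To complete the proof of Theorem \ref{main} we show that $d(t_+)\to0$ and $d(t_-)\to1$.

\subsection{The upper bound}
Let $f$ be the density of an arbitrary initial law with respect to $\mu$, so that $P_tf$ is the density at time $t$. Run $(\xi_t)$ from $\hat\mu$ and put $R_t=U_tf^{\xi_0}$. By \eqref{mass} and \eqref{forw},
\begin{equation}\label{means}
\bbE_{\hat\mu}[\langle R_t\rangle]\le C\quad(t\ge0),\qquad \bbE_{\hat\mu}[\max R_0]\le Cn.
\end{equation}
For $R\ge0$ let
\[
J(R)=\Var\sqrt R=\frac1{2n^2}\sum_{x,y}\bigl(\sqrt{R(x)}-\sqrt{R(y)}\bigr)^2.
\]
This function is convex, and it is bounded both by $\max R$ and by $\cE(R)/\min R$. The Hellinger bound on total variation, \eqref{mf} and \eqref{forw} give
\begin{equation}\label{hell}
\|(P_tf)\mu-\mu\|_{\rm TV}^2\le\Var_\mu\sqrt{P_tf}\le Cn\,\bbE_{\hat\mu}[J(R_t)].
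\end{equation}

Fix an integer $k$ and let $T=3k\tau_1=o(\log n)$. Let $A$ be the event $\{\max R_T>n^{-3}\max R_0\}$. By \eqref{means} and the maximum principle, $\bbE_{\hat\mu}[\bbI_{A^c}J(R_{t_+})]\le Cn^{-2}$.

On $A$, the second inequality of Proposition \ref{harnack} holds, and $J(R_{t_+})\le\cE(R_{t_+})/\min R_T$. Moreover $\cE(R_{T+1})\le C(\max R_T)^2$ by \eqref{decay0}. Conditioning at time $T+1$ and applying Proposition \ref{decay}, we get
\begin{align*}
\bbE_{\hat\mu}[\bbI_AJ(R_{t_+})]&\le n^{o(1)}e^{-2\gamma t_+}\,\bbE_{\hat\mu}\Bigl[\bbI_A\frac{(\max R_T)^2}{\min R_T}\Bigr]\\
&\le n^{-1-\e+C/k+o(1)}\,\bbE_{\hat\mu}[\min R_T].
\end{align*}
The last expectation is bounded by \eqref{means}. Hence $d(t_+)^2\le C/n+n^{-\e+C/k+o(1)}$. This tends to zero if $k$ is large enough.

\subsection{The lower bound}
We use the statistic $\ell=\ell_\psi$ of \eqref{corr}, in the spirit of Wilson's method \cite{W}. Since $\ell$ is not an eigenfunction of $\cL$, we must show that its linear response persists for perturbations much larger than thermal fluctuations. For $\xi\in\Omega_{m-1}$ define
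\[
K_t(\xi)=\cE\bigl(\psi,(P_t\ell)^\xi\bigr)=\bbE_\xi\bigl[\cE(U_t\psi,\psi)\bigr].
\]
By \eqref{dir}, $\hat\mu(K_t)$ is the left side of \eqref{corr}.

\begin{Le}\label{response}
Uniformly in $\xi,\xi'\in\Omega_{m-1}$ and $0\le t\le\gamma^{-1}\log n$,
\[
|K_t(\xi)-K_t(\xi')|\le n^{o(1)}e^{-\gamma t}\bigl(|\xi-\xi'|/n\bigr)^\alpha.
\]
\end{Le}

\begin{proof}
Use the basic coupling, with evolution operators $U,U'$. Put $\theta=|\xi-\xi'|/n$, $R'_u=U'_u\psi$ and $t_j=\min(j,t)$. Then
\[
U_t\psi-R'_t=\sum_{0\le j<t}U_{t_{j+1},t}\,e_j,\qquad e_j=U_{t_j,t_{j+1}}R'_{t_j}-R'_{t_{j+1}}.
\]
For $u\le t$ we have $\bbE[(\osc R'_u)^2]\le n^{o(1)}e^{-2\gamma u}$. If $u\ge\tau_1$, this follows from \eqref{osc} and Proposition \ref{decay}. If $u<\tau_1$, it follows from \eqref{deloc} and the maximum principle. Lemma \ref{stab}, together with \eqref{deloc} when $j=0$, now gives $\bbE[\cE(e_j)]\le n^{o(1)}\theta^{2\alpha}e^{-2\gamma j}$. Conditioning at time $t_{j+1}$ and applying Proposition \ref{decay} again,
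\[
\bbE\bigl[\cE(U_{t_{j+1},t}\,e_j)\bigr]\le n^{o(1)}\theta^{2\alpha}e^{-2\gamma t}.
\]
There are $O(\log n)$ terms, so the triangle and Schwarz inequalities conclude the proof.
\end{proof}

Let $h=\psi/\|\psi\|_\infty$. For $\beta\in[0,1/2]$, let $\mu^\beta$ and $\hat\mu^\beta$ be the probability measures obtained from $\mu$ and $\hat\mu$ by weighting with
\[
w_\beta(\eta)=\prod_x(1+\beta h(x))^{\eta(x)}.
\]
They are the canonical measures for the rates $g_x/(1+\beta h(x))$, so they satisfy the analogue of \eqref{mf}. Hence, if $Z$ is $1$--Lipschitz for the distance $|\xi-\xi'|$,
\[
\Bigl|\frac d{d\beta}\hat\mu^\beta(Z)\Bigr|=\bigl|\Cov_{\hat\mu^\beta}\bigl(Z,\ell_{h/(1+\beta h)}\bigr)\bigr|\le Cn.
\]
By Kantorovich duality, $\hat\mu^\beta$ and $\hat\mu$ can be coupled at mean distance at most $C\beta n$. Take $\beta=n^{-\e/4}$. Lemma \ref{response}, Jensen's inequality and \eqref{corr} give
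\begin{equation}\label{tilt}
\hat\mu^\beta(K_t)\ge\bigl(n^{-o(1)}-n^{o(1)}\beta^\alpha\bigr)e^{-\gamma t}\ge n^{-o(1)}e^{-\gamma t},\qquad t\le\gamma^{-1}\log n.
\end{equation}

Start the process from $\mu^\beta$. Its density $f=w_\beta/\mu(w_\beta)$ satisfies $f^\xi=(1+\beta h)w_\beta(\xi)/\mu(w_\beta)$. By \eqref{mass}, the ratio $r=\hat\mu(w_\beta)/\mu(w_\beta)$ lies in $[c,C]$. By \eqref{dir},
\[
-\frac d{dt}\mu^\beta(P_t\ell)=\fD_\mu(f,P_t\ell)=\frac{zr\beta}{\|\psi\|_\infty}\,\hat\mu^\beta(K_t).
\]
Integrate over $[t_-,t_-+1]$ and use \eqref{deloc} and \eqref{tilt}. At one of the two endpoints $t$ we must have
\begin{equation}\label{signal}
|\mu^\beta(P_t\ell)-\mu(\ell)|\ge n^{1/2+\e/4-o(1)}.
\end{equation}

It remains to bound the variance. By \eqref{lin} and \eqref{decay0}, $\cE((P_u\ell)^\xi)\le e^{-2a_-u}$ for all $\xi$. By \eqref{forw}, $\hat\mu(\max(P_uf)^\xi)\le\hat\mu(\max f^\xi)\le C$. We compute the quadratic variation of the martingale $P_{t-u}\ell(\eta_u)$ by means of \eqref{add}, and use \eqref{mf} for its initial value:
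\[
\Var\ell(\eta_t)\le\Var_{\mu^\beta}(P_t\ell)+2z\int_0^t\hat\mu\bigl(\max(P_uf)^\xi\bigr)e^{-2a_-(t-u)}du\le Cn.
\]
Also $\Var_\mu\ell\le Cn$. By \eqref{signal} and Chebyshev's inequality, $d(t)\to1$. Since $d$ is nonincreasing, $d(t_-)\to1$. \qed

\section{Proof of the Homogenization Lemma}\label{homproof}

We first treat one function $\psi$ in equilibrium, and then pass to arbitrary initial configurations by concentration. Write $D_xf(\eta)=f(\eta+\delta_x)-f(\eta)$. The chain on $\bbN$ with birth rate $\varphi$ and death rate $g_x$ has spectral gap bounded below in terms of $a_-$; see \cite[Theorem 3.1]{CDP}. By tensorization,
\begin{equation}\label{prod}
\Var_\nu f\le C\sum_x\nu\bigl((D_xf)^2\bigr).
\end{equation}

\subsection{The equilibrium estimate}
The next lemma is a form of the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}. The graph enters only through return probabilities.

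\begin{Le}\label{BG}
Uniformly in $\psi$ and $s\le1$, we have $\nu(\Theta_\psi^2)\le o(1)\,\|\bbL\psi\|^2$.
\end{Le}

\begin{proof}
All functions of $\eta$ in this proof have polynomial growth, and we write $\|\cdot\|_\nu$ for the norm in $L^2(\nu)$. Put
\[
W_x=g_x(\eta(x))-\varphi-\bar a(x)\bigl(\eta(x)-\nu(\eta(x))\bigr),\qquad W[w]=\sum_xw(x)W_x.
\]
Then $\cL\ell_\psi=\ell_{\bbA\psi}+W[\bbL\psi]$, and therefore
\begin{equation}\label{duh}
P_s\ell_\psi-\ell_{e^{s\bbA}\psi}=\int_0^sP_uW\bigl[\bbL e^{(s-u)\bbA}\psi\bigr]du.
\end{equation}
The variable $W_x$ is centered and has bounded variance. By the one--site case of \eqref{prod} and the Riesz representation theorem, there is $v_x=v_x(\eta(x))$ such that
\[
\nu(v_x^2)\le C,\qquad \nu(W_xf)=\varphi\,\nu(v_xD_xf).
\]
The identity extends to functions $f$ of all coordinates by conditioning. The choice of $\bar a$ makes $W_x$ orthogonal to $\eta(x)$, so $\nu(v_x)=0$.

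Let $r=(\tau/\log n)^{1/2}$, which tends to zero. For large $n$ we have $r\le\tau$, and the spectral theorem and Jensen's inequality give
\[
q:=\max_{x,y}p_r(x,y)\le\max_xp_\tau(x,x)^{r/\tau}\le(2/n)^{r/\tau}\longrightarrow0.
\]
In $\nu(W[w]f)=\varphi\sum_xw(x)\nu(v_xD_xf)$ we insert the decomposition
\[
D_xf(\eta)=\bigl(f^\eta-e^{r\bbL}f^\eta\bigr)(x)+\sum_yp_r(x,y)D_yf(\eta).
\]
Since $\|h-e^{r\bbL}h\|^2\le r\cE(h)$ for all $h$, the first term contributes at most $C\sqrt n\,\|w\|\,(r\fD_\nu(f))^{1/2}$ in absolute value, by \eqref{dir}. The second contributes exactly $\nu(Yf)$, where
\[
Y=\sum_xw(x)p_r(x,x)W_x+\sum_{x\ne y}w(x)p_r(x,y)\,v_x\,(g_y-\varphi).
\]
Both $v_x$ and $g_y-\varphi$ are centered, so terms indexed by different unordered pairs are orthogonal. Hence $\nu(Y^2)\le C\sum_{x,y}w(x)^2p_r(x,y)^2\le Cnq\|w\|^2$. We have shown that
\[
|\nu(W[w]f)|\le C\sqrt n\,\|w\|\bigl(\sqrt{r\fD_\nu(f)}+\sqrt q\,\|f\|_\nu\bigr).
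\]

Take $f=P_{2u}W[w]$ and use $\fD_\nu(P_uF)\le\|F\|_\nu^2/u$ with $F=P_uW[w]$. Together with the trivial bound on $\|W[w]\|_\nu$, this gives
\[
\|P_uW[w]\|_\nu\le C\sqrt n\,\|w\|\min\bigl\{1,\sqrt{r/u}+\sqrt q\bigr\}.
\]
Using the same inequality for $\fD_\nu$ once more,
\[
\fD_\nu(P_uW[w])^{1/2}\le C\sqrt n\,\|w\|\,u^{-1/2}\bigl((r/u)^{1/4}+\sqrt q\bigr).
\]
Insert this in \eqref{duh}, noting that $\|\bbL e^{u\bbA}\psi\|\le C\|\bbL\psi\|$. By \eqref{dir} and \eqref{lin}, the Dirichlet form of the left side of \eqref{duh} equals $n\varphi\,\nu(\Theta_\psi^2)$. Thus $\nu(\Theta_\psi^2)^{1/2}\le C(r^{1/4}+\sqrt q)\|\bbL\psi\|$.
\end{proof}

\subsection{Arbitrary initial configurations}
Choose $b\in(0,1/4)$ with $3b\le a_-\e$, and put $\beta=n^{2b-1}$. Fix $\psi\in\cH$ with $\cE(\psi)=1$. The statements below hold for large $n$, uniformly in $\psi$.

By Lemma \ref{BG}, the set $A=\{\Theta_\psi\le\delta/4\}$ has $\nu(A)\ge1/2$. Let $Z(\xi)=\min_{\xi'\in A}|\xi-\xi'|$. The basic coupling, Lemma \ref{stab} for the reversed coefficients, and \eqref{deloc} give
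\[
|\Theta_\psi(\xi)-\Theta_\psi(\xi')|\le n^{o(1)}\bigl(|\xi-\xi'|/n\bigr)^\alpha\qquad(\xi,\xi'\in\bbN^V).
\]
Consequently,
\begin{equation}\label{near}
Z(\xi)\le n^{1-b}\quad\Longrightarrow\quad\Theta_\psi(\xi)\le\delta/2.
\end{equation}
The function $F=e^{\beta Z/2}$ belongs to $L^2(\nu)$, equals one on $A$, and satisfies $|D_xF|\le\beta F$. By \eqref{prod},
\[
\nu\bigl((F-1)^2\bigr)\le2\Var_\nu F\le Cn\beta^2\nu(F^2).
\]
Since $n\beta^2\to0$, we get $\nu(e^{\beta Z})\le2$.

Let $t\ge\e\log n$ and $G=P_te^{\beta Z}$. By the basic coupling, $\log G$ is $\beta$--Lipschitz on $\bbN^V$. Moving a particle has a much smaller effect than adding one. Indeed, \eqref{back} and \eqref{dob} give
\[
\osc G^\xi\le Ce^{-a_-(t-2\tau_1)}\beta\,G(\xi)\le n^{-1-b+o(1)}\min G^\xi.
\]
Any two elements of $\Omega_{m-1}$ are joined by fewer than $m$ moves of one particle to an arbitrary site. So $G$ varies by at most a factor $2$ on $\Omega_{m-1}$.

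Since $\nu(G)\le2$ and $\Var_\nu|\eta|\le Cn$, some configuration with $G\le4$ lies within distance $C\sqrt n$ of $\Omega_{m-1}$. As $\beta\sqrt n\to0$, we conclude that $G\le10$ on $\Omega_{m-1}$. Markov's inequality and \eqref{near} yield
\[
\bbP_\xi\bigl(\Theta_\psi(\xi_t)>\delta/2\bigr)\le10\,e^{-n^b},\qquad \xi\in\Omega_{m-1}.
\]

Finally, the unit sphere of $(\cH,\cE)$ has a $1/2$--net with at most $5^{\dim\cH}\le\exp(n^{o(1)})$ points. The map $\psi\mapsto\Theta_\psi(\xi)$ is a seminorm, so its supremum on the sphere is at most twice its maximum on the net. A union bound proves Lemma \ref{hom}. \qed

\section{Proof of Theorem \ref{all}}\label{allsec}

If $0\le f\le1$, then \eqref{back} and \eqref{dob} give $\osc(P_tf)^\xi\le Ce^{2\tau-a_-t}$ for $t\ge2\tau_1$. Moving the particles one at a time and using \eqref{trivial}, we get $d(t)\le Cn^3e^{-a_-t}$. This is the upper bound.

For the lower bound we may pass to a subsequence along which $\tau/\log n$ converges. If the limit is zero, Theorem \ref{main} applies. Otherwise $\tau\ge\kappa\log n$ for some fixed $\kappa>0$, and we look for a small set which traps the particles.

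Choose $x$ with $np_\tau(x,x)=3/2$, and let $f_t=np_t(x,\cdot)$. Then $\Var f_0\le n$ and $\Var f_{\tau/2}=1/2$. Since $\lambda=1$, we have $\Var f_t\ge e^{\tau/2}/2$ for $t\le\tau/4$. The derivative of $\log\Var f_t$ is $-2\cE(f_t)/\Var f_t$. Hence, for some $t\le\tau/4$, the function $f=f_t$ satisfies
\[
\cE(f)\le\frac4\kappa\|f\|^2,\qquad \|f\|^2\ge\frac12n^{\kappa/2},\qquad \langle f\rangle=1.
\]
The set $B=\{f>\|f\|/2\}$ has at most $3n^{1-\kappa/4}$ sites. The test function $(f-\|f\|/2)_+$ shows that its principal Dirichlet eigenvalue is at most $16/\kappa$. Let $y$ be a maximum point of a nonnegative principal eigenfunction. Started at $y$, the walk $S$ stays in $B$ up to time $u$ with probability at least $e^{-16u/\kappa}$.

Start all particles at $y$ and label them. We can realize them as time changes of $m$ independent copies of $S$, where the clock of a particle at $x$ runs at speed $g_x(\eta(x))/\eta(x)\le a_+$. At time $t=\kappa^2(128a_+)^{-1}\log n$, the number of particles in $B$ therefore dominates a binomial variable with parameters $m$ and $n^{-\kappa/8}$. Under $\mu$ its mean is at most $C|B|\le Cn^{1-\kappa/4}$, because $\mu(g_x)=z/n$ by \eqref{add}. Thus $d(t)\to1$. \qed

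\appendix
\section{The supercritical percolation cluster}

We prove Theorem \ref{perc}. Constants now depend on $\bbQ$ and $d$, and all statements hold almost surely on $\{0\in\cC\}$. Let $n=|\cC_N|$, and let $\lambda,\tau$ refer to $\cC_N$. By Theorem \ref{main} it suffices to show that
\begin{equation}\label{goal}
n\sim\theta_*(2N)^d,\qquad \tau=O(N^2),\qquad N^2\lambda\to\pi^2\sigma/4.
\end{equation}

Mathieu and Remy \cite[Section 1.3]{MR} proved that, for large $N$, the edge boundary in $\cC_N$ of any set $A$ with $|A|\le n/2$ satisfies
\[
|\partial A|\ge cN^{d/d_N-1}|A|^{1-1/d_N},\qquad d_N=d+2d\,\frac{\log\log N}{\log N}.
\]
In particular $|\partial A|/|A|\ge cN^{-1}(n/|A|)^{1/(d+1)}$. The positive conductances lie in $[c_1,c_0]$. So this gives $\lambda\ge cN^{-2}$ by Cheeger's inequality, and $\tau\le CN^2$ through a Nash inequality \cite[Theorems 3.3.11 and 2.3.1]{SC}.

By \cite{AP}, the chemical distance from $0$ to $y\in\cC$ is at most $C|y|$ for large $|y|$. There are thus a deterministic integer $K$ and a finite $r_0(\omega)$ such that, for $r\ge r_0$, the graph $\cC_{Kr}$ contains $\cC\cap[-r,r]^d$ and has gap at least $cr^{-2}$. Fix $\delta>0$. By the ergodic theorem, for large $N$ every cube $\Delta\subset[-N,N]^d$ of side $\delta N$ contains a point $x\in\cC$ with $r_0(T_x\omega)\le\delta N$. Therefore:

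\smallskip
\noindent(P) $\cC\cap\Delta$ is contained in a connected subgraph of $\cC$ which lies within distance $C\delta N$ of $\Delta$ and has gap at least $c(\delta N)^{-2}$.

\smallskip
Chaining overlapping cubes, we see that $\cC_N$ contains every point of $\cC\cap[-N,N]^d$ at distance more than $C\delta N$ from the boundary. As $\delta$ is arbitrary, the ergodic theorem gives
\[
N^{-d}\sum_{x\in\cC_N}G(x/N)\to\theta_*\int G
\]
for continuous $G$, where integrals are over $[-1,1]^d$. This proves the first claim in \eqref{goal}.

Let $G(u)=\sin(\pi u_1/2)$, and let $\chi$ nearly attain the infimum in \eqref{sigma} for $v=e_1$. The test function $G(x/N)+N^{-1}\partial_1G(x/N)\chi(T_x\omega)$ and the ergodic theorem give $\limsup N^2\lambda\le\pi^2\sigma/4$.

For the reverse inequality, take a subsequence along which $N^2\lambda\to\lambda_*$. Let $f_N$ be an eigenfunction for $\lambda$ with $\|f_N\|=1$. Then $\|f_N\|_\infty\le\frac32e^{\lambda\tau}\le C$. By (P), the function $f_N$ differs in mean square by $O(\delta)$ from its averages over a grid of cubes of side $\delta N$; the boundary layer is controlled by the uniform bound. Along a further subsequence these averages converge for all dyadic $\delta$. We thus obtain a bounded function $F$ on $[-1,1]^d$ such that
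\begin{equation}\label{strong}
N^{-d}\sum_{x\in\cC_N}\bigl(f_N(x)-G(x/N)\bigr)^2\to\theta_*\int(F-G)^2\qquad\text{for all continuous }G.
\end{equation}
In particular $\int F=0$ and $\int F^2=2^d$.

In the weighted $L^2$ space of \eqref{sigma}, let $v^i=(v^i_k(\omega))_{k\le d}$ be the projection of the constant field $e_i$ on the orthogonal complement of the gradients. Put $j^i_k=\omega(0,e_k)\bbI_{0\in\cC}\,v^i_k$. By orthogonality and \eqref{sigma},
\[
\sum_k\bigl(j^i_k-j^i_k\circ T_{-e_k}\bigr)=0,\qquad \bbQ[j^i_l]=\sum_k\bbQ[j^i_kv^l_k]=\theta_*\sigma\,\bbI_{i=l}.
\]
For a smooth vector field $\Psi$ with compact support in $(-1,1)^d$, set
\[
I_N=N^{1-d}\sum_{x,i,k}\Psi_i(x/N)\,j^i_k(T_x\omega)\bigl(f_N(x+e_k)-f_N(x)\bigr).
\]
For large $N$ only bonds of $\cC_N$ contribute. Summation by parts, \eqref{strong} and the ergodic theorem give $I_N\to-\theta_*\sigma\int F\operatorname{div}\Psi$. On the other hand, the Schwarz inequality and the ergodic theorem give
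\[
\limsup I_N^2\le2^d\theta_*\lambda_*\cdot\theta_*\sigma\int|\Psi|^2.
\]
Hence $F\in H^1$ and $\sigma\int|\nabla F|^2\le2^d\lambda_*=\lambda_*\int F^2$. The first nonzero Neumann eigenvalue of $[-1,1]^d$ is $\pi^2/4$, so $\lambda_*\ge\pi^2\sigma/4$. This proves \eqref{goal}. \qed

\end{document}
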